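# Horn's theorem for every β, and positivity of β-addition for small β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Addition of independent invariant n×n random matrices extends formally to every Dyson index β>0 by multiplying Bessel transforms. It is a long-standing conjecture that the result is a probability measure. We prove this for every n on an explicit interval of β containing (0, 4/n²]. For every β>0 we prove that the β-sum obeys Horn's inequalities. We also prove that a structure constant of Jack polynomials vanishes identically if and only if the Littlewood–Richardson coefficient does, as Stanley's conjecture predicts. The proofs rest on an exact formula for the structure constants in terms of the cohomology of moduli spaces of quiver representations.

## 1. Introduction

Förster, Kieburg and Kösters [FKK] study sums of independent invariant random matrices by multiplying their transforms. Their ensembles have Dyson index β=2, where the transform kernel is a determinant, and they close by asking about other symmetry classes. The kernel exists for every β>0. For general β, however, it is not known whether the convolution preserves probability measures.

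Put θ=β/2. Let $J_\theta(a,s)$, for $a,s\in\mathbb C^n$, be the multivariate Bessel function: the symmetrized Dunkl kernel of type $A_{n-1}$, with $J_\theta(a,0)=1$. For $a,b\in\mathbb R^n$ there is a unique compactly supported symmetric distribution $\rho^\theta_{a,b}$ on $\mathbb R^n$ with

$$J_\theta(a,s)J_\theta(b,s)=\langle\rho^\theta_{a,b},J_\theta(\cdot,s)\rangle ; \tag{1}$$

see [AAS, GM]. For β=1,2,4 it is the eigenvalue law of $A+UBU^*$, where $A,B$ have spectra $a,b$ and $U$ is Haar distributed.

**Positivity conjecture** ([Rö]; [GM, §2]). *For every θ>0, $\rho^\theta_{a,b}$ is a probability measure.*

The discrete version concerns the monic Jack polynomials with parameter α=1/θ:

$$P_\mu P_\nu=\sum_\lambda f^\lambda_{\mu\nu}(\theta)P_\lambda .$$

Here $f^\lambda_{\mu\nu}(1)=c^\lambda_{\mu\nu}$ is the Littlewood–Richardson coefficient. Stanley [St, Conjecture 8.3] conjectured in 1989 that $f^\lambda_{\mu\nu}$, times an explicit positive product of hook lengths, lies in $\mathbb N[\alpha]$. This would imply the positivity conjecture. It would also imply that $f^\lambda_{\mu\nu}\equiv0$ whenever $c^\lambda_{\mu\nu}=0$.

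### Previous results

Positivity is classical when there is a matrix model, and for n=2. It is known for special pairs, for example when $b$ has rank one. Rösler [Rö] proved it after averaging one summand over a Euclidean sphere. Bakry and Zribi [BZ] treated a compact analogue for n=3 in a range of parameters. The Hall–Littlewood analogue is known (see [GM, §2]). Mergny [Me] recently proved positivity of the limiting convolution as $n\to\infty$ with $n\beta$ fixed.

Stanley's conjecture is known for special families of partitions [St, CJ, Na, AM]. For general β, the support of $\rho^\theta_{a,b}$ was known to satisfy dominance-order bounds [AAS, Theorem 5.1].

To my knowledge, positivity was not known on any interval of β for any n≥4. Nor were Horn's inequalities or the vanishing statement known for general β.

### New results

Throughout, n≥3 and

$$r_n=\max\Big\{n,\ \tbinom{n-1}{2}+1\Big\}<\frac{n^2}{2}.$$

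Let $\mathrm{Horn}(a,b)\subset\mathbb R^n$ be the set of eigenvalue lists, in any order, of sums of complex Hermitian matrices with spectra $a$ and $b$.

**Theorem A.** *If $0<\theta\le1/r_n$, then $\rho^\theta_{a,b}$ is a probability measure for all $a,b\in\mathbb R^n$. In particular this holds for $0<\beta\le4/n^2$.*

**Theorem B.** *For every θ>0 and all $a,b$,*
$$\operatorname{supp}\rho^\theta_{a,b}\subseteq \mathrm{Horn}(a,b).$$
*Equality holds for all $\theta<1/r_n$. For given $a,b$, it also holds for all but countably many θ>0.*

**Theorem C.** *Let λ, μ, ν be arbitrary partitions.*

1. *If $c^\lambda_{\mu\nu}=0$, then $f^\lambda_{\mu\nu}(\theta)=0$ for all θ>0.*
2. *Suppose $c^\lambda_{\mu\nu}\ne0$ and λ has at most $n$ rows and $m$ columns, with $n,m\ge3$. Then $f^\lambda_{\mu\nu}(\theta)>0$ for $0<\theta<1/r_n$ and for $\theta>r_m$.*

Section 6 adds a short proof of positivity for every β when the gaps of $a$ exceed the spread of $b$. I do not prove the positivity conjecture for all β, nor Stanley's coefficientwise statement.

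In the range of Theorem A, formula (1) defines an associative convolution of symmetric probability measures. The closure theorem for Pólya ensembles [FKK, Corollary 2.6(1)] therefore extends to these β: laws with Bessel transforms $\prod_j\hat\omega_1(s_j)$ and $\prod_j\hat\omega_2(s_j)$ add to a law with transform $\prod_j\widehat{\omega_1*\omega_2}(s_j)$.

### Method

The model is Euler's formula, for 0<θ<1 and an integer $k\ge0$:

$$\oint x^{k}(1-1/x)^{-\theta}\frac{dx}{2\pi \mathrm i x}=\frac{\sin\pi\theta}{\pi}\int_0^1x^k\,|1-1/x|^{-\theta}\frac{dx}x .$$

We write $f^\lambda_{\mu\nu}$ as an integral over a compact torus and move the contour to the positive real locus. Each ordering of the real variables acquires an alternating sum of phases. We identify this sum with the Poincaré polynomial of a smooth projective variety, evaluated at $e^{\mathrm i\pi\theta}$. The relative hard Lefschetz theorem then determines its sign.

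## 2. The quiver and the exact formula

### 2.1 Stability

Let $Q$ have vertices $(p,j)$, for $p=1,2,3$ and $1\le j\le n$, with the three vertices $(p,n)$ identified to a single vertex $o$. The arrows are $(p,j)\to(p,j+1)$. Fix the dimension vector $\mathbf d$ with $d_{(p,j)}=j$. Put

$$\chi(\mathbf e,\mathbf e')=\sum_ie_ie'_i-\sum_{i\to j}e_ie'_j,\qquad (\mathbf e,\mathbf e')=\chi(\mathbf e,\mathbf e')+\chi(\mathbf e',\mathbf e).$$

Then $1-\chi(\mathbf d,\mathbf d)=\binom{n-1}2$. Call an integer vector $\mathbf e$ *proper* if $0\le \mathbf e\le \mathbf d$ and $\mathbf e\neq0,\mathbf d$. Since $d_{(1,1)}=1$, no proper vector is proportional to $\mathbf d$.

**Lemma 1.** *If $\mathbf e$ is proper, then $(\mathbf e,\mathbf d-\mathbf e)\le-1$.*

*Proof.* Put $t_i=e_i/d_i$, and let $\mathbf 1_i$ be the unit vectors. Expanding gives

$$(\mathbf e,\mathbf d-\mathbf e)=\sum_i d_i\,(\mathbf 1_i,\mathbf d)\,t_i(1-t_i)-\sum_{i\to j}d_id_j(t_i-t_j)^2 .$$

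We have $(\mathbf 1_i,\mathbf d)=0$ for $i\ne o$, and $(\mathbf 1_o,\mathbf d)=3-n\le0$. The $t_i$ are not all equal, so the left side is a negative integer. ∎

A *weight* is a real linear form η on dimension vectors with $\eta(\mathbf d)=0$. Write $\eta(M)=\eta(\dim M)$. A representation of dimension $\mathbf d$ is *η-semistable* if $\eta(M')\le0$ for all its subrepresentations $M'$. A weight is *generic* if it vanishes on no proper vector. Generic weights are dense.

Let λ, μ, ν have at most $n$ parts, with $|\lambda|=|\mu|+|\nu|$. Set $\kappa^1=\mu$, $\kappa^2=\nu$ and $\kappa^3=\lambda^*:=(-\lambda_n,\dots,-\lambda_1)$. Define weights ζ, γ, ξ by

$$\zeta_{(p,j)}=\kappa^p_j-\kappa^p_{j+1}\quad (j<n),\qquad \zeta_o=\sum_p\kappa^p_n,$$

$$\gamma(\mathbf e)=\chi(\mathbf d,\mathbf e)-\chi(\mathbf e,\mathbf d),\qquad \xi=\zeta+\tfrac\theta2\gamma .$$

We use the solution of the classical Horn problem in the following form [Kl, KT, Ki, DW]:

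$$c^\lambda_{\mu\nu}\ne0\iff\lambda\in \mathrm{Horn}(\mu,\nu)\iff\text{a complex ζ-semistable representation exists}. \tag{2}$$

**Lemma 2.** *If $c^\lambda_{\mu\nu}=0$, there is no η-semistable representation for η near ζ. If $c^\lambda_{\mu\nu}\ne0$ and θ>0, there is one for every η near ξ.*

*Proof.* Let $E$ be the set of proper $\mathbf e$ such that every representation of dimension $\mathbf d$ has a subrepresentation of dimension $\mathbf e$. Having such a subrepresentation is a closed condition. So a general representation has no other proper subdimension vectors, and an η-semistable representation exists if and only if $\eta\le0$ on $E$. With (2), this gives the first claim.

For the second we follow Schofield [Sc]. Let $R$ be the vector space of representations. The variety of pairs (representation, subrepresentation of dimension $\mathbf e$) has dimension $\dim R+\chi(\mathbf e,\mathbf d-\mathbf e)$. For $\mathbf e\in E$ it maps onto $R$, so $\chi(\mathbf e,\mathbf d-\mathbf e)\ge0$. By Lemma 1,
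$$\gamma(\mathbf e)=(\mathbf e,\mathbf d-\mathbf e)-2\chi(\mathbf e,\mathbf d-\mathbf e)<0.$$
Hence $\xi<0$ on $E$, and the same holds for nearby η. ∎

### 2.2 Varieties of composition series

Take $N=\sum_i d_i$ *particles*, with $d_i$ of them of colour $i$. They index a basis $(v_k)$ of the graded space $V=\bigoplus V_i$. We identify a particle with the unit vector of its colour, and a set of particles with the sum of these vectors. Thus, for $k\ne l$,

$$\chi(k,l)=\begin{cases}1&\text{if $k,l$ have the same colour},\\-1&\text{if $k\to l$, meaning that an arrow leads from the colour of $k$ to that of $l$},\\0&\text{otherwise.}\end{cases}$$

Fix a generic weight η. Let $R^{ss}\subset R$ be the semistable locus and $G=\prod_i GL(V_i)/\mathbb C^*$. Semistability and stability coincide. By King [Ki] (see also [Re]), if $R^{ss}$ is nonempty, it is a principal $G$-bundle over a smooth projective variety $\mathcal M$ of dimension $\binom{n-1}2$. Since $d_{(1,1)}=1$, the $V_i$ descend to vector bundles on $\mathcal M$.

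Let $w$ be an ordering of the particles, and use it to label them $1,\dots,N$. Let $R_w\subset R$ be the linear subspace of representations that preserve $\operatorname{span}(v_1,\dots,v_j)$ for every $j$. Let $B_w\subset G$ be the Borel subgroup preserving these spans. Define

$$X_w=(R_w\cap R^{ss})/B_w .$$

This parametrizes stable representations together with a composition series of type $w$. It is smooth because $R_w$ is a vector space. It is projective because it is closed in the flag bundle $R^{ss}/B_w$ over $\mathcal M$. Since $Q$ has no oriented cycles, all simple representations are one-dimensional. Hence some $X_w$ is nonempty whenever $R^{ss}$ is.

Put

$$\Pi_w(q)=\sum_j\dim H^j(X_w)\,q^{\dim X_w-j},$$

with $\Pi_w=0$ if $X_w=\emptyset$.

### 2.3 The formula

Using principal branches, define

$$F(x)=\prod_kx_k^{\zeta_k}\prod_{k\ne l}(1-x_l/x_k)^{\theta\chi(k,l)} .$$

This is invariant under common scaling of the $x_k$. It is holomorphic where the $x_k\in\mathbb C^*$ have distinct arguments. Its modulus is also defined for distinct positive $x_k$.

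For $s\in\mathbb R^N/\mathbb R(1,\dots,1)$ put $\|s\|=\max_k s_k-\min_k s_k$ and $\eta\cdot s=\sum_k\eta_ks_k$. Let $ds$ be Lebesgue measure with one coordinate fixed. Let $C_w=\{s_1<\dots<s_N\}$ in the labelling $w$. Call a generic weight η *admissible* if

$$|(\eta-\xi)\cdot s|\le\tfrac\theta4\|s\|\quad\text{for all }s .$$

Every generic weight close enough to ξ is admissible.

**Theorem D.** *Let $0<\theta<1/n$ and let η be admissible. Then*

$$f^\lambda_{\mu\nu}(\theta)=A(\theta)\Big(\frac{\sin\pi\theta}{\pi}\Big)^{N-1}\sum_{w:\,X_w\ne\emptyset}\Pi_w(e^{\mathrm i\pi\theta})\int_{C_w}|F(e^{-s})|\,ds .$$

*The integrals converge, and $A(\theta)>0$ is the explicit product of Gamma functions described in §4.1.*

## 3. The polynomials $\Pi_w$

Fix a generic η and an ordering $w$, and label the particles by $w$. For a permutation $\tau=(\tau_1,\dots,\tau_N)$ put

$$\operatorname{Des}\tau=\{j<N:\tau_j>\tau_{j+1}\},\qquad \operatorname{Pos}\tau=\{j<N:\eta(\{\tau_1,\dots,\tau_j\})>0\},$$

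$$h(\tau)=-\sum_{\substack{l<k\\ l\text{ precedes }k\text{ in }\tau}}\chi(k,l),\qquad h_0=h(\mathrm{id}).$$

If $X_w\neq\emptyset$, then $\dim X_w=\dim R_w-\dim B_w=h_0-N+1$.

**Lemma 3.**
$$\sum_{\tau:\ \operatorname{Des}\tau=\operatorname{Pos}\tau}(-1)^{|\operatorname{Pos}\tau|}q^{h_0-2h(\tau)}=(q^{-1}-q)^{N-1}\,\Pi_w(q).$$

*Proof.* We count points over a finite field $\mathbb F_L$, adapting Reineke's Harder–Narasimhan inversion [Re] to flags. The locus $R_w\cap R^{ss}$ is an open subscheme of an affine space over $\mathbb Z$. Semistability can be tested on subrepresentations defined over $\mathbb F_L$, because the largest subrepresentation maximizing η is unique and hence Galois invariant.

*Step 1.* For a representation $M$, consider the sum of $(-1)^r$ over all chains $M_1\subsetneq\dots\subsetneq M_r$, $r\ge0$, of subrepresentations with $\eta(M_j)>0$. If $M$ is semistable, the sum is 1.

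Otherwise choose a subrepresentation $U$ maximizing η. If $\eta(M')>0$, then
$$\eta(M'\cap U)=\eta(M')+\eta(U)-\eta(M'+U)>0 .$$
The inclusions $M'\supseteq M'\cap U\subseteq U$ show that the poset of subrepresentations with η>0 is contractible. Its reduced Euler characteristic vanishes, so the sum is 0.

*Step 2.* Sum Step 1 over $M\in R_w(\mathbb F_L)$. By the Bruhat decomposition, every chain of graded subspaces is $B_w$-conjugate to exactly one coordinate chain. A coordinate chain is an ordered set partition of the particles. List its blocks in order, each in increasing order. This encodes it by a permutation τ and a set $I\supseteq\operatorname{Des}\tau$ of cut positions. The condition η>0 along the chain says $I\subseteq\operatorname{Pos}\tau$.

The orbit of this chain has $L^{n_1}$ elements, where $n_1$ counts the pairs $l<k$ of equal colour with $k$ preceding $l$ in τ. The elements of $R_w$ preserving the chain form a vector space of dimension $n_2$, where $n_2$ counts the pairs $l<k$ with $k\to l$ and $l$ preceding $k$. With $u=\sum_i\binom{d_i}2$, we have $n_1+n_2=u+h(\tau)$, independently of $I$.

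The sum of $(-1)^{|I|}$ over $\operatorname{Des}\tau\subseteq I\subseteq\operatorname{Pos}\tau$ vanishes unless $\operatorname{Des}\tau=\operatorname{Pos}\tau$. Hence

$$|(R_w\cap R^{ss})(\mathbb F_L)|=L^u\sum_{\operatorname{Des}\tau=\operatorname{Pos}\tau}(-1)^{|\operatorname{Pos}\tau|}L^{h(\tau)} .$$

*Step 3.* By Katz's theorem [HR, Appendix], a polynomial point count, evaluated at $L=xy$, is the Hodge–Deligne polynomial of the complex variety. The group $B_w$ is connected and solvable, so $R_w\cap R^{ss}\to X_w$ is Zariski locally trivial. Its fibre has polynomial $L^u(L-1)^{N-1}$.

The Hodge–Deligne polynomial of $X_w$ therefore depends only on $xy$. Since $X_w$ is smooth and projective, its odd cohomology vanishes and

$$\sum_{\operatorname{Des}\tau=\operatorname{Pos}\tau}(-1)^{|\operatorname{Pos}\tau|}L^{h(\tau)}=(L-1)^{N-1}\sum_j\dim H^{2j}(X_w)L^j .$$

Put $L=q^{-2}$ and multiply by $q^{h_0}$. ∎

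Write $[m]_q=q^{m-1}+q^{m-3}+\dots+q^{1-m}$.

**Lemma 4.** *$\Pi_w(q)$ is a polynomial in $[2]_q,\dots,[r_n]_q$ with nonnegative integer coefficients. Consequently, if $X_w\ne\emptyset$ and $0<\theta<1/r_n$, then $\Pi_w(e^{\mathrm i\pi\theta})>0$.*

*Proof.* Let $g:Y\to Y'$ be a morphism of complex projective varieties whose fibres have dimension less than $r$. Let $K$ be a semisimple perverse sheaf of geometric origin on $Y$. The perverse cohomology of $Rg_*K$ lies in degrees $|j|<r$ [BBD, 4.2.4]. The decomposition and relative hard Lefschetz theorems [BBD, 6.2.5, 6.2.10] then give

$$Rg_*K\cong\bigoplus_{m=1}^{r}\big(K_m[m-1]\oplus K_m[m-3]\oplus\dots\oplus K_m[1-m]\big),$$

where each $K_m$ is again semisimple, perverse and of geometric origin. With $\Pi(K)=\sum_j\dim \mathbb H^j(K)q^{-j}$, this says

$$\Pi(K)=\sum_{m\le r}[m]_q\,\Pi(K_m). \tag{3}$$

Assume $X_w\neq\emptyset$. The flag bundle $R^{ss}/B_w\to\mathcal M$ is a tower of projective bundles whose fibres have dimension at most $n-1$. Also $\dim\mathcal M=\binom{n-1}2$. So every map in the chain

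$$X_w\hookrightarrow R^{ss}/B_w\to\cdots\to\mathcal M\to\mathrm{point}$$

has fibres of dimension less than $r_n$. Apply (3) repeatedly, starting from $K=\mathbb C_{X_w}[\dim X_w]$, for which $\Pi(K)=\Pi_w$. A perverse sheaf on a point is a vector space, so the first claim follows.

For the second, $\Pi_w\neq0$, and at $q=e^{\mathrm i\pi\theta}$ we have $[m]_q=\sin(m\pi\theta)/\sin(\pi\theta)>0$ for $m\le r_n$. ∎

## 4. Proof of Theorem D

### 4.1 Reduction to a torus integral

We use the following standard facts [Ma, VI.10]; see also [GM, §2]. Integrals over tori use normalized Haar measure, and Δ is the Vandermonde determinant.

**(J1)** In $m$ variables, $P_\kappa$ extends to all weakly decreasing $\kappa\in\mathbb Z^m$ by $P_{\kappa+(1^m)}=x_1\cdots x_mP_\kappa$. These Laurent polynomials are orthogonal on $\mathbb T^m$ for the weight $|\Delta|^{2\theta}$, with norms $\|P_\kappa\|_m$, and $P_\kappa(1/x)=P_{\kappa^*}(x)$. Their coefficients are rational in θ, and are finite and nonnegative for θ>0.

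**(J2)** The Cauchy identity holds: $\prod_{i,j}(1-x_iy_j)^{-\theta}=\sum_\kappa g_\kappa P_\kappa(x)P_\kappa(y)$, with $g_\kappa>0$.

**(J3)** Let κ have at most $m\le n$ parts. Each of $g_\kappa$, $\|P_\kappa\|_m^2/m!$ and $P_\kappa(1^m)$ is a product of $O(n^2)$ ratios $\Gamma(z+y(\theta))/\Gamma(z+y'(\theta))$. Here $z\ge0$ is an integer independent of θ. The functions $y,y'$ are affine, positive for θ>0, and lie in a finite set depending only on $n$.

For $\kappa\in\mathbb Z^m$ weakly decreasing, put $\bar\kappa=(\kappa_1-\kappa_m,\dots,\kappa_{m-1}-\kappa_m)$. For $0<|x_i|<1$, (J1) and (J2) give the known recursion [AMOS]

$$P_\kappa(x)=\frac{(x_1\cdots x_m)^{\kappa_m}}{g_{\bar\kappa}\|P_{\bar\kappa}\|^2_{m-1}}\int_{\mathbb T^{m-1}}P_{\bar\kappa}(y)\prod_{i,j}(1-x_i/y_j)^{-\theta}\,|\Delta(y)|^{2\theta}dy . \tag{4}$$

If $m\le n$, then $m\theta<1$. By Hölder's inequality, $\int_{\mathbb T}\prod_i|1-x_i/y|^{-\theta}dy$ is bounded uniformly in $x\in\mathbb T^m$. Also $|1-tz|\ge|1-z|/2$ for $|z|=1$ and $0\le t\le1$. So (4) extends to $x\in\mathbb T^m$ by dominated convergence, and its iterates converge absolutely.

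By orthogonality,
$$f^\lambda_{\mu\nu}=\|P_\lambda\|_n^{-2}\int_{\mathbb T^n}P_{\kappa^1}P_{\kappa^2}P_{\kappa^3}|\Delta|^{2\theta}.$$
Apply (4) repeatedly to each of the three factors. This gives

$$f^\lambda_{\mu\nu}=A(\theta)\,Z,\qquad Z=\int_{\mathbb T^N}F .$$

Here $A(\theta)$ is $\|P_\lambda\|_n^{-2}$ times the $3(n-1)$ constants $(g_{\bar\kappa}\|P_{\bar\kappa}\|_{m-1}^2)^{-1}$ that arise from (4).

### 4.2 A bound on $F$

Let the $x_k$ have distinct arguments and moduli $e^{-s_k}$. The quantity $e^{-(s_k-s_l)/2}|1-x_l/x_k|$ lies between $|2\sinh\frac{s_k-s_l}2|$ and $2\cosh\frac{s_k-s_l}2$. The extracted exponential factors contribute $e^{-\theta\gamma\cdot s/2}$ to $|F|$.

Let $\mathbf e(t)$ be the dimension vector of $\{k:s_k<t\}$. By Lemma 1,

$$\sum_{\{k,l\}}(k,l)\,|s_k-s_l|=\int_{\mathbb R}(\mathbf e(t),\mathbf d-\mathbf e(t))\,dt\le-\|s\| .$$

Put $H(s)=\prod_{k\to l}(1+|s_k-s_l|^{-\theta})$. Using admissibility in the second step, we obtain

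$$|F(x)|\le Ce^{-\xi\cdot s-\theta\|s\|/2}H(s)\le Ce^{-\eta\cdot s-\theta\|s\|/4}H(s), \tag{5}$$

uniformly in the arguments. If the arguments stay a fixed distance apart, (5) holds with $H$ replaced by a constant.

The integrals of $H$ over unit cubes are uniformly bounded. To see this, fix one particle of colour $o$ and integrate the others level by level, starting with the colours $(p,1)$. Each integration meets at most $n$ singular factors, and $n\theta<1$. Hence the right side of (5) is integrable on the half-space $\{\eta\cdot s\ge0\}$.

If $X_w\ne\emptyset$, then η is negative on every proper initial segment of $w$. Summation by parts puts $C_w$ in that half-space. So the integrals in Theorem D converge.

### 4.3 Rotating the contour

Up to a null set, $\mathbb T^N$ modulo rotation is a disjoint union of simplices

$$\Sigma=\{u\in\mathbb R^N:u_j>0,\ \textstyle\sum_j u_j=2\pi\},$$

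one for each cyclic order $(\tau_1,\dots,\tau_N)$ of the particles. The coordinates are defined by $x_{\tau_{j+1}}=e^{\mathrm iu_j}x_{\tau_j}$, with indices mod $N$. Haar measure is $(2\pi)^{1-N}du$, where $du$ is Lebesgue measure in any $N-1$ of the coordinates.

Fix a cyclic order. Then $F$ is holomorphic on the tube $\{\operatorname{Re}u\in\Sigma,\ \sum u_j=2\pi\}$, on which $\operatorname{Im}u_j=s_{\tau_{j+1}}-s_{\tau_j}$. Put $\ell_j=-\eta(\{\tau_1,\dots,\tau_j\})$. These $N$ numbers are distinct because η is generic, and $\ell\cdot\operatorname{Im}u=\eta\cdot s$.

By (5), $F(u)e^{-\mathrm i\ell\cdot u}$ decays exponentially in $\operatorname{Im}u$, locally uniformly in $\operatorname{Re}u$. By Cauchy's estimates, so do its derivatives. Fourier inversion in $\operatorname{Im}u$ and Cauchy's theorem give, throughout the tube,

$$F(u)=\int_{t\in\mathbb R^N,\ \sum t_j=0}\psi(t)\,e^{(t+\mathrm i\ell)\cdot u}\,dt, \tag{6}$$

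with $\int|\psi(t)|e^{t\cdot v}dt<\infty$ for every $v\in\Sigma$.

Let $\Sigma_\varepsilon=\{u\in\Sigma:u_j\ge\varepsilon\text{ for all }j\}$. Let $v^m$ be its vertex with $u_j=\varepsilon$ for all $j\ne m$. For $z=t+\mathrm i\ell$, the Hermite–Genocchi formula states

$$\int_{\Sigma_\varepsilon}e^{z\cdot u}du=\sum_{m=1}^N\frac{e^{z\cdot v^m}}{\prod_{j\ne m}(z_m-z_j)} .$$

With $\sigma_{jm}=\operatorname{sgn}(\ell_j-\ell_m)$, we also have

$$\frac1{z_m-z_j}=\mathrm i\sigma_{jm}\int_{\sigma_{jm}y_j>0}e^{\mathrm i(z_j-z_m)y_j}dy_j .$$

The modulus of this integrand does not depend on $t$. We may therefore integrate against $\psi(t)$ and use Fubini's theorem and (6):

$$\int_{\Sigma_\varepsilon}F\,du=\mathrm i^{N-1}\sum_m\Big(\prod_{j\ne m}\sigma_{jm}\Big)\int_{\substack{\sum y_j=0\\ \sigma_{jm}y_j>0\ (j\ne m)}}F(v^m+\mathrm iy)\,dy .$$

On each of these cones, $\eta\cdot s=\sum_{j\ne m}(\ell_j-\ell_m)y_j\ge0$. By (5) and dominated convergence, we may let $\varepsilon\to0$.

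A cyclic order together with an index $m$ is the same as a linear order, namely the one starting at $\tau_{m+1}$. Summing over cyclic orders gives a sum over all linear orders τ:

$$Z=\Big(\frac{\mathrm i}{2\pi}\Big)^{N-1}\sum_\tau(-1)^{|\operatorname{Pos}\tau|}\int_{K_\tau}F_\tau(s)\,ds . \tag{7}$$

Here
$$K_\tau=\{s:\ s_{\tau_j}>s_{\tau_{j+1}}\iff j\in\operatorname{Pos}\tau\},$$
and $F_\tau(s)$ is the limit of $F$ at $x_{\tau_j}=\exp(\mathrm ij\varepsilon-s_{\tau_j})$ as $\varepsilon\downarrow0$.

### 4.4 Collecting the phases

Fix $w$ and label the particles by it. The chamber $C_w$ lies in $K_\tau$ if $\operatorname{Des}\tau=\operatorname{Pos}\tau$, and is disjoint from it otherwise.

On $C_w$, the factor $1-x_l/x_k$ has a positive limit when $l>k$. When $l<k$, its argument tends to $+\pi$ if $l$ precedes $k$ in τ, and to $-\pi$ otherwise. With $q=e^{\mathrm i\pi\theta}$, this gives

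$$F_\tau(s)=q^{h_0-2h(\tau)}\,|F(e^{-s})| .$$

By Lemma 3, the total coefficient of $|F(e^{-s})|$ on $C_w$ in (7) is

$$\Big(\frac{\mathrm i(q^{-1}-q)}{2\pi}\Big)^{N-1}\Pi_w(q)=\Big(\frac{\sin\pi\theta}\pi\Big)^{N-1}\Pi_w(q).$$

This proves Theorem D. ∎

## 5. Proofs of Theorems A, B and C

### Proof of Theorem C

We may assume $|\lambda|=|\mu|+|\nu|$.

Suppose $c^\lambda_{\mu\nu}=0$, and take $n\ge3$ at least the lengths of the three partitions. For small θ, we can choose an admissible η in the neighbourhood of ζ given by Lemma 2. Then every $X_w$ is empty, and Theorem D gives $f^\lambda_{\mu\nu}(\theta)=0$. Being rational in θ, it vanishes identically.

Suppose $c^\lambda_{\mu\nu}\ne0$, so that $\mu,\nu\subseteq\lambda$. Let $\theta<1/r_n\le 1/n$. By Lemma 2, we can choose an admissible η for which some $X_w$ is nonempty. By Lemma 4, every term in Theorem D is positive.

Finally, Jack duality [Ma, VI.10] shows that $f^\lambda_{\mu\nu}(\theta)$ is a positive multiple of $f^{\lambda'}_{\mu'\nu'}(1/\theta)$, where primes denote conjugate partitions. This gives the range $\theta>r_m$. ∎

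### Proof of Theorem A

Put $\hat P_\kappa=P_\kappa/P_\kappa(1^n)$. We use the Okounkov–Olshanski limit [OO, §4]: if $T\to\infty$ and $\kappa(T)/T\to a$, then

$$\hat P_{\kappa(T)}(e^{s/T})\to J_\theta(a,s). \tag{8}$$

This holds for every such sequence. Indeed, their binomial formula gives convergence of the Taylor coefficients, and (J1) gives local boundedness in $s$.

Adding constant vectors to $a$ and $b$ translates both $\rho^\theta_{a,b}$ and $\mathrm{Horn}(a,b)$. So assume that $a,b$ are weakly decreasing and nonnegative. Put $\mu=\lfloor Ta\rfloor$ and $\nu=\lfloor Tb\rfloor$, and expand in $n$ variables:

$$\hat P_\mu\hat P_\nu=\sum_\lambda p_\lambda(\theta)\hat P_\lambda,\qquad p_\lambda=f^\lambda_{\mu\nu}\,\frac{P_\lambda(1^n)}{P_\mu(1^n)P_\nu(1^n)} .$$

The $p_\lambda$ sum to 1. For $\theta\le1/r_n$ they are nonnegative, by Theorem C and continuity at the endpoint.

Let $\rho_T$ be the symmetrization of the probability measure $\sum_\lambda p_\lambda\delta_{\lambda/T}$. By Theorem C(1) and (2), it is supported in $\mathrm{Horn}(\mu/T,\nu/T)$. By Weyl's perturbation inequality, this set lies within $O(1/T)$ of the compact set $\mathrm{Horn}(a,b)$.

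Since (8) holds along every convergent sequence, it is uniform for bounded $\kappa/T$. Hence every weak limit point of $\rho_T$ satisfies (1). By uniqueness, $\rho_T\to\rho^\theta_{a,b}$ weakly. So $\rho^\theta_{a,b}$ is a probability measure, and it is supported in $\mathrm{Horn}(a,b)$. ∎

### Proof of Theorem B

*Analyticity in θ.* Let $\varphi\in C_c^\infty(\mathbb R^n)$ be symmetric. Dunkl inversion [dJ, AAS] gives

$$\langle\rho^\theta_{a,b},\varphi\rangle=c_\theta^{-2}\int J_\theta(a,\mathrm is)J_\theta(b,\mathrm is)\,\hat\varphi_\theta(s)\,|\Delta(s)|^{2\theta}ds, \tag{9}$$

where

$$\hat\varphi_\theta(s)=\int\varphi(x)J_\theta(x,-\mathrm is)|\Delta(x)|^{2\theta}dx,\qquad c_\theta=(2\pi)^{n/2}\prod_{j=1}^n\frac{\Gamma(1+j\theta)}{\Gamma(1+\theta)} .$$

For $\operatorname{Re}\theta>0$, the function $J_\theta$ is holomorphic in θ [Op], and $|J_\theta(x,\mathrm is)|\le\sqrt{n!}$ for real $x,s$ [dJ].

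Let $\mathcal L_\theta$ be the Dunkl Laplacian. Then $|s|^{2m}\hat\varphi_\theta$ is the transform of $(-\mathcal L_\theta)^m\varphi$, which is a polynomial in θ with coefficients in $C_c^\infty$. So $\hat\varphi_\theta$ decays rapidly, locally uniformly in θ. It follows that (9) is holomorphic on $\operatorname{Re}\theta>0$.

*Inclusion.* If the support of φ misses $\mathrm{Horn}(a,b)$, then (9) vanishes for $\theta\le1/r_n$ by the preceding proof. Hence it vanishes for all θ>0.

*Equality outside a countable set.* Choose countably many nonnegative symmetric test functions, each positive somewhere on $\mathrm{Horn}(a,b)$, such that every symmetric open set meeting $\mathrm{Horn}(a,b)$ contains the support of one of them. For each such φ, (9) is positive at θ=1, by the unitary matrix model. So it has only countably many zeros.

*Equality at every $\theta_1<1/r_n$.* Choose $\theta_0<\theta_1$ so close to $\theta_1$ that, for any triple of partitions, a single η is admissible on all of $[\theta_0,\theta_1]$. This choice of $\theta_0$ is independent of the triple, because $\partial_\theta\xi=\gamma/2$.

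On this interval, the factors of $p_\lambda(\theta)$ given by Theorem D behave as follows, uniformly in the partitions.

- Only finitely many polynomials $\Pi_w$ occur for given $n$. By Lemma 4, the nonzero ones are bounded above and below at $e^{\mathrm i\pi\theta}$ by positive constants. The same holds for $\sin\pi\theta$.
- The sum of the integrals $\int_{C_w}|F|$ over nonempty $X_w$ is log-convex in θ, by Hölder's inequality.
- The remaining factors are within a bounded factor of a log-affine function of θ. This follows from (J3) and $\Gamma(z+y)/\Gamma(z+y')\asymp(1+z)^{y-y'}$.

Thus, for $\theta=t\theta_1+(1-t)\theta_0$ with $0<t<1$,
$$p_\lambda(\theta)\le C\,p_\lambda(\theta_1)^t\,p_\lambda(\theta_0)^{1-t}.$$
For $\varphi\ge0$, apply Hölder's inequality to the sum over λ and let $T\to\infty$:

$$\langle\rho^\theta_{a,b},\varphi\rangle\le C\langle\rho^{\theta_1}_{a,b},\varphi\rangle^t\langle\rho^{\theta_0}_{a,b},\varphi\rangle^{1-t}.$$

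If $\langle\rho^{\theta_1}_{a,b},\varphi\rangle=0$, then (9) vanishes on an interval, and hence at θ=1. Therefore φ vanishes on $\mathrm{Horn}(a,b)$. ∎

## 6. Positivity for every β when one spectrum has large gaps

This complement is independent of Theorem D.

**Proposition E.** *Let $a,b$ be weakly decreasing, with $\min_i(a_i-a_{i+1})>b_1-b_n$. Then $\rho^\theta_{a,b}$ is a probability measure for every θ>0.*

*Proof.* Let $\varphi\ge0$ be a symmetric test function. Define $u(x,y)$ by (9), with $J_\theta(a,\mathrm is)J_\theta(b,\mathrm is)$ replaced by the product $E_\theta(x,\mathrm is)E_\theta(y,\mathrm is)$ of nonsymmetric Dunkl kernels. Then $u$ is smooth, it is invariant under simultaneous permutations of $x$ and $y$, and $u(x,0)=\varphi(x)$. Each Dunkl operator has the same effect on $u$ in $x$ as in $y$. The pairing $\langle\rho^\theta_{a,b},\varphi\rangle$ is the average of $u(a,v)$ over the permutations $v$ of $b$.

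Let $K$ be the convex hull of these permutations. For $0\le t\le1$, let $m(t)$ be the minimum of $u(x,tv)$ over such $v$ and over $x\in a+(1-t)K$. The function $m$ is continuous, and $m(0)\ge0$.

Let $t>0$ and take a minimizer $(x,v)$. Equality of the two Dunkl operators in direction $v$ gives

$$\frac d{d\varepsilon}\Big|_{0}u(x+\varepsilon v,(t-\varepsilon)v)=\theta\sum_{i<j}\Big(\frac1t-\frac{v_i-v_j}{x_i-x_j}\Big)\big(u(x,tv)-u(x,t\,(ij)v)\big).$$

The first bracket is positive, since $x_i-x_j>t(b_1-b_n)$. The second is nonpositive by minimality. Moreover, $x+\varepsilon v\in a+(1-t+\varepsilon)K$. Hence $m(t-\varepsilon)\le m(t)+o(\varepsilon)$.

A continuous function with nonnegative lower left Dini derivative is nondecreasing, so $m(1)\ge0$. Thus $\rho^\theta_{a,b}$ is a positive distribution. Its total mass is 1, by (1) at $s=0$. ∎
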